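# Regularized M-estimators form an asymptotically complete class in high-dimensional linear regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** In linear models with Gaussian design, arbitrary covariance and dimension at most proportional to the sample size, we show that asymptotically nothing is lost by using only regularized M-estimators, provided convexity is not imposed. (i) To every prior on a bounded set we attach a bounded number of explicit loss-penalty pairs. The pair with the smallest objective value attains the Bayes risk, without knowledge of the noise density. (ii) Every estimator is dominated by such a tuned M-estimator, uniformly over the signal and the noise density. For Gaussian noise of known variance, one penalized least-squares estimator suffices. Penalized least squares therefore attains the minimax risk, with its sharp constant, on every bounded parameter set. These comparisons hold up to an arbitrarily small additive error and an arbitrarily small fraction of the sample size. (iii) When the noise density is known, we obtain the residual distribution and show that the selected tuning parameter estimates the out-of-sample error.

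**Keywords:** M-estimator, Adaptive tuning, Complete class, Bayes risk, Non-convex penalty.

## 1. Introduction

Let $y=X\beta^*+\varepsilon$ be a linear model in which the rows $x_1,\dots,x_n\in\mathbb R^p$ of $X$ are iid $N(0,\Sigma)$. With $\|b\|_\Sigma=\|\Sigma^{1/2}b\|$, the out-of-sample error of a vector $b$ is $\|b-\beta^*\|_\Sigma^2$. By a regularized M-estimator we mean a global minimizer of
$$b\mapsto\sum_{i=1}^n\rho(y_i-x_i^\top b)+g(b),\tag{1.1}$$
where the loss $\rho$ and the penalty $g$ are fixed before $(X,y)$ is observed. Neither has to be convex.

Bellec and Shen (2022) showed how to select, from the data, the best pair $(\rho,g)$ in a given list of convex pairs. This leaves two questions. Which pairs should be in the list? And how far is the best M-estimator from the best of all estimators?

We answer both with the following construction. Let $\Pi$ be a probability measure on $\mathbb B=\{b:\|b\|_\Sigma\le1\}$, let $h$ be a density on $\mathbb R$, and for $v>0$ let $h_v=h*N(0,v)$. Define
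$$\rho_{h,v}(r)=\sup_{w\in\mathbb R}\Big\{-\log h_v(w)-\frac{(w-r)^2}{2v}\Big\},\tag{1.2}$$
$$G_v(b)=\inf\Big\{\mathrm{KL}(Q\|\Pi):\int\beta\,dQ(\beta)=b,\ \int\|\beta-b\|_\Sigma^2\,dQ(\beta)\le v\Big\}.\tag{1.3}$$
The function $G_v$ is lower semicontinuous and infinite outside $\mathbb B$. For a small constant $\eta>0$, let $(\hat h,\hat v)$ minimize
$$\mathrm{Crit}(h,v)=\min_b\Big\{\sum_{i=1}^n\rho_{h,v}(y_i-x_i^\top b)+G_v(b)-n\,\eta^{1+\|b\|_\Sigma^2}\Big\}\tag{1.4}$$
over a finite grid, and let $\hat\beta_\Pi$ be a corresponding minimizer in $b$. Thus $\hat\beta_\Pi$ is an M-estimator whose tuning criterion is its own objective value. The last term in (1.4) breaks near-ties in favor of small norms.

### 1.1 Contributions

1. For every prior $\Pi$, with any dependence between coordinates, $\hat\beta_\Pi$ asymptotically attains the Bayes risk (Theorem 1). No log-concavity, stability or signal-to-noise condition is needed, and the noise density may be unknown and heavy-tailed.
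2. The estimators $\hat\beta_\Pi$ form an asymptotically complete class. Any estimator is matched by one of them at every signal and noise density simultaneously (Theorem 2).
3. With known noise density, $\hat v$ estimates the out-of-sample error, and the residuals have a proximal representation (Theorem 4).

We work under two assumptions.

**Assumption 1.1.** For a constant $\gamma$ we have $p\le\gamma n$. The covariance $\Sigma$ is invertible and $\beta^*\in\mathbb B$. Given $(\beta^*,f)$, the rows of $X$ are iid $N(0,\Sigma)$, and the $\varepsilon_i$ are iid with density $f\in\mathcal N$ and independent of $X$.

The radius of $\mathbb B$ is a normalization, since $y$ can be rescaled. Call a positive density *regular* if its logarithm is $C^2$ with bounded first and second derivatives. Student and logistic densities are regular.

**Assumption 1.2.** For constants $\kappa\in(0,1]$ and $M$, one of the following holds.

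- **(U)** $\mathcal N$ is the set of all densities $f$ with total variation at most $M$ and $\int|u|^\kappa f(u)\,du\le M$.
- **(K)** $\mathcal N=\{f\}$ for one fixed density in that set, which is either regular or $N(0,\sigma^2)$.

The grid in (1.4) is $\mathcal H\times\{1/N,2/N,\dots,1\}$. The finite set $\mathcal H$ and the integer $N$ depend only on $(\eta,\mathcal N)$ and are specified in the appendices. In case (K), $\mathcal H=\{f\}$.

Each theorem involves an accuracy $\alpha\in(0,1)$, and we put $n_\alpha=\lfloor(1-\alpha)n\rfloor$. The phrase "for $\eta$ small and $n$ large" means $\eta\le\eta_0(\alpha,\gamma,\mathcal N)$ and $n\ge n_0(\eta,\alpha,\gamma,\mathcal N)$. These thresholds do not depend on $p$, $\Sigma$ or any prior.

### 1.2 Related works

Data-driven risk estimates for convex pairs are developed in Bellec and Shen (2022) and Bellec (2025, 2026). The search for the best pair in this regime began with Bean et al. (2013), who found the optimal unpenalized loss for known log-concave noise. Advani and Ganguli (2016) argued from message-passing equations that an M-estimator attains the Bayes error when signal and noise are iid and log-concave. The loss (1.2) comes from these two works.

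Convex pairs are not enough in general. For iid signals and Gaussian noise, Celentano and Montanari (2022) showed that least squares with a symmetric convex penalty misses the Bayes risk unless a Gaussian smoothing of the prior is log-concave; see also Tan et al. (2026). Non-convex M-estimators have been analyzed under stability conditions or for large $n/p$ (Vilucchio et al., 2025; Montanari and Saeed, 2026); see also Liu et al. (2026). Gribonval and Machart (2013) wrote the posterior mean under Gaussian noise as a penalized least-squares estimator, but their penalty depends on the realized matrix $X$.

Without its last term, the objective in (1.4) is a form of the Thouless–Anderson–Palmer (TAP) free energy (Krzakala et al., 2014; Rangan et al., 2016). Qiu and Sen (2023) justified it for the spherical prior with large noise. For iid priors, isotropic design and Gaussian noise, Celentano et al. (2023) proved that it has a local minimizer close to the posterior mean. Our results concern global minimizers, arbitrary priors and covariances, and unknown noise. We know of no earlier complete class theorem in this regime.

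The proofs borrow several ideas:

- reading a penalized likelihood as a code length (Barron and Cover, 1991), and the link between coding and exponential moments of Gaussian suprema (Mourtada, 2023);
- applying Gordon's inequality to exponential moments (Stojnic, 2013);
- using many nearly orthogonal replicas (Subag, 2024);
- decorrelating a posterior by a weak Gaussian observation (Eldan, 2020; El Alaoui and Montanari, 2022);
- constructing a prior by a fixed point, as for the neutral measures of Levin (1976).

The results have three main limitations. The design is Gaussian. The penalty uses $\Sigma$, unlike the criterion of Bellec and Shen. Finally, the guarantees are statistical: for some priors, attaining the Bayes risk is believed to be computationally hard (Barbier et al., 2019), and we give no algorithm for (1.4).

## 2. Bayes optimality for arbitrary priors

Given a prior on $(\beta^*,f)$, let $\mathrm{Bayes}(k)$ be the infimum of $\mathbb E\|\tilde\beta-\beta^*\|_\Sigma^2$ over all measurable functions $\tilde\beta$ of the first $k$ observations. Call $(b,h,v)$ an *approximate minimizer* if its objective in (1.4) is within $\eta^2n$ of the overall minimum.

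**Theorem 1.** *Let Assumptions 1.1 and 1.2 hold, with $\eta$ small and $n$ large. Draw $(\beta^*,f)$ from any prior on $\mathbb B\times\mathcal N$ whose first marginal $\Pi_0$ satisfies $\mathrm{KL}(\Pi_0\|\Pi)\le\eta^3n$. Then*
$$\mathbb E\|\hat\beta_\Pi-\beta^*\|_\Sigma^2\le\mathrm{Bayes}(n_\alpha)+\alpha.\tag{2.1}$$
*The same bound holds for the expected supremum of $\|b-\beta^*\|_\Sigma^2$ over all approximate minimizers.*

By orthogonality of the posterior mean, (2.1) gives
$$\mathbb E\big\|\hat\beta_\Pi-\mathbb E[\beta^*\mid X,y]\big\|_\Sigma^2\le\mathrm{Bayes}(n_\alpha)-\mathrm{Bayes}(n)+\alpha.$$
So the M-estimator is close to the posterior mean, unless the Bayes risk drops abruptly just before sample size $n$.

The theorem contains two forms of adaptivity. If the prior fixes $f$, the benchmark knows the noise density, while in case (U) the estimator does not. If $\Pi$ is the uniform mixture of at most $e^{\eta^3n}$ priors, then the same estimator satisfies (2.1) under each of them.

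The proof has three steps. Write
$$L(b,h,v)=\sum_{i=1}^n\rho_{h,v}(y_i-x_i^\top b)+G_v(b).$$
First, $\exp(-\min L)$ has total mass at most $e^{o(n)}$ as a function of the data. This Kraft inequality prevents $\min L$ from falling much below the negative log marginal likelihood. Second, a point near the posterior mean almost attains that value. Third, consider the vectors $b$ that disagree with $\beta^*$ in a direction computed from the earlier observations. They define a code that fails an independence test on the remaining observations, so they cannot be near-minimizers. Taking the direction of the posterior mean identifies $\hat\beta_\Pi$.

## 3. A complete class theorem

The next result makes no assumption on how the signal is generated.

**Theorem 2.** *Let Assumptions 1.1 and 1.2 hold, with $\eta$ small and $n$ large. For every estimator $\tilde\beta$ based on $n_\alpha$ observations, there is a finitely supported $\Pi$ such that*
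$$\mathbb E_{\beta^*,f}\|\hat\beta_\Pi-\beta^*\|_\Sigma^2\le\mathbb E_{\beta^*,f}\|\tilde\beta-\beta^*\|_\Sigma^2+2\alpha\qquad\text{for all }(\beta^*,f)\in\mathbb B\times\mathcal N.$$

For $h=N(0,\sigma^2)$, formula (1.2) becomes
$$\rho_{h,v}(r)=\frac{r^2}{2\sigma^2}+\frac12\log\big(2\pi(\sigma^2+v)\big).\tag{3.1}$$
The tuning parameter can then be absorbed into the penalty. Indeed, $\hat\beta_\Pi$ minimizes $\|y-Xb\|^2/(2\sigma^2)+g(b)$ with
$$g(b)=\min_v\Big\{G_v(b)+\frac n2\log(\sigma^2+v)\Big\}-n\eta^{1+\|b\|_\Sigma^2}.$$
Applying Theorem 2 to an estimator whose maximum risk is within $\alpha$ of the minimax risk gives the following.

**Corollary 3.** *Let Assumption 1.1 hold with $N(0,\sigma^2)$ noise, and let $n\ge n_0(\alpha,\gamma,\sigma)$. For every nonempty $K\subset\mathbb B$ there is a deterministic penalty whose penalized least-squares estimator $\hat\beta$ satisfies*
$$\sup_{\beta^*\in K}\mathbb E\|\hat\beta-\beta^*\|_\Sigma^2\le\inf_{\tilde\beta}\sup_{\beta^*\in K}\mathbb E\|\tilde\beta-\beta^*\|_\Sigma^2+3\alpha,$$
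*where the infimum is over all estimators based on $n_\alpha$ observations.*

## 4. Residual distribution and out-of-sample error

Let $Z\sim N(0,1)$ be independent of the noise, and write $\mathrm{prox}[v\rho](w)=\arg\min_r\{v\rho(r)+(w-r)^2/2\}$. In case (K), let $\nu_v$ be the law of
$$\mathrm{prox}[v\rho_{f,v}](\varepsilon_1+\sqrt v\,Z).$$
The proof shows that this proximal map is single-valued even when the loss is not convex. Let $d_{BL}$ be the bounded Lipschitz distance.

**Theorem 4.** *In the setting of Theorem 1 and case (K), let $r=y-X\hat\beta_\Pi$. With probability at least $1-\alpha$,*
$$\Big|\hat v-\|\hat\beta_\Pi-\beta^*\|_\Sigma^2\Big|\le\alpha,\qquad d_{BL}\Big(\frac1n\sum_{i=1}^n\delta_{r_i},\ \nu_{\hat v}\Big)\le\alpha.$$

The representation of Bellec and Shen for convex pairs involves two scalars. Its proximal parameter is estimated from derivatives of the estimator, and its Gaussian variance is the out-of-sample error. For the pairs (1.2)–(1.3), both roles are played by $\hat v$.

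## 5. Examples

**Binary signals.** Let $\Sigma=I_p/p$ and let $\Pi$ be uniform on $\{-1,1\}^p$. Then
$$G_v(b)=\sum_{j=1}^p\Big[\frac{1+b_j}2\log(1+b_j)+\frac{1-b_j}2\log(1-b_j)\Big]$$
if $b\in[-1,1]^p$ and $\|b\|^2/p\ge1-v$, and $G_v(b)=\infty$ otherwise. The only non-convexity of $G_v$ is the lower bound on the norm.

**Log-concave models.** If $h$ is log-concave, then $\rho_{h,v}(r)=\sup_u\{-\log h_v(r+u)-u^2/(2v)\}$ is convex. If $\Pi$ is log-concave, then $G_v$ is convex: along Wasserstein geodesics the mean is linear, while the variance and $\mathrm{KL}(\cdot\|\Pi)$ are convex (McCann, 1997). Moreover $u\mapsto-n\eta^{1+u}$ is increasing and concave, so it is the minimum of its tangent lines. The last term of (1.4) is therefore a ridge penalty whose positive level is tuned by the same criterion. In case (K) with log-concave noise, a tuned *convex* M-estimator thus satisfies (2.1) for every log-concave prior on $\mathbb B$ and every covariance.

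## Appendix A. Proof of the main results

**Notation.** The change of variable $b\mapsto\Sigma^{1/2}b$ reduces everything to $\Sigma=I_p$. Constants $C,c>0$ depend only on $(\gamma,\mathcal N)$. Asymptotic notation refers to $n\to\infty$ with all accuracy parameters fixed, and is uniform in $p$ and in the priors. We write $\mathrm{Ent}$ for Shannon or differential entropy, and $I$ for mutual information. In the Gaussian case of (K) we set $\kappa=2$.

**Organization of the proofs.** Section A.1 specifies $\mathcal H$ and states three propositions. Section A.2 deduces the theorems from them. The propositions are proved in Appendix B.

### A.1 Preliminaries

**The losses.** Substituting $w=r+\lambda v$ in (1.2) gives
$$e^{-\rho_{h,v}(r)}=\inf_{\lambda\in\mathbb R}\mathbb E\big[h(r-\sqrt vZ)\,e^{-\lambda\sqrt vZ}\big].\tag{A.1}$$
Suppose $\log h$ is $L_0$-Lipschitz. Then so are $\log h_v$ and $\rho_{h,v}$, and the infimum is attained at some $|\lambda|\le L_0$. For $v\le1$, the function $|\rho_{h,v}+\log h|$ is bounded in terms of $L_0$ only.

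We choose $\mathcal H$ so that each $f\in\mathcal N$ has some $h(f)\in\mathcal H$ with
$$\mathrm{KL}(f\|h(f))\le\eta^3,\qquad\mathbb E_f\,\rho_{h(f),v}(\varepsilon_1+uZ)\le\mathrm{Ent}(f)+C\log(1/\eta)\tag{A.2}$$
for all $|u|\le2$ and $v\le1$. In case (K), the choice $h(f)=f$ works by the preceding remarks or by (3.1).

In case (U), the class $\mathcal N$ is totally bounded in $L^1$, and $\|f\|_\infty\le M$. Let $h_0$ be the Cauchy density and $\omega=\eta^3/8$. Let $\mathcal H$ consist of the regular densities $h=(1-\omega)f_0+\omega h_0$, where $f_0$ ranges over a finite set of smooth compactly supported densities forming an $L^1$-net of $\mathcal N$.

On the set $\{f_0\ge(1-\omega)f\}$ we have $\log(f/h)\le4\omega$. Its complement has $f$-probability at most $\|f-f_0\|_1/\omega$. There, $\log(f/h)\le\log(M/(\omega h_0))$, and this bound has a second moment under $f$ that is bounded over $\mathcal N$. For a fine enough net, the Cauchy–Schwarz inequality gives the first part of (A.2). The second part follows from $\rho_{h,v}\le\rho_{h_0,v}+\log(1/\omega)$ and $\mathrm{Ent}(f)\ge-\log M$.

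**Side information.** Place ourselves in the setting of Theorem 1. Let $s$ be uniform on $[0,\sqrt n]$ and let $\zeta\sim N(0,I_p)$, independent of each other and of everything else. Define
$$\xi=\big(h(f),\ \lceil N\|\beta^*\|^2\rceil,\ s,\ s\beta^*+\sqrt s\,\zeta\big).$$
This variable is used only in the analysis. Let $\mathcal F_k$ be generated by $\xi$ and the first $k$ observations. Let $m_k$ and $\Gamma_k$ be the conditional mean and covariance of $\beta^*$ given $\mathcal F_k$.

For fixed $s$, the Gaussian observation carries information at most $s/2$, and $\frac{d}{ds}\mathbb E\,\mathrm{tr}\,\Gamma_k=-\mathbb E\,\mathrm{tr}\,\Gamma_k^2$ (El Alaoui and Montanari, 2022). Averaging over $s$ gives
$$I(\beta^*;\xi)=o(n),\qquad\mathbb E\,\mathrm{tr}\,\Gamma_k^2\le n^{-1/2}.\tag{A.3}$$
Now $\|\beta^*-m_k\|^2=\|\beta^*\|^2-\|m_k\|^2-2m_k^\top(\beta^*-m_k)$, and $\xi$ determines $\|\beta^*\|^2$ up to $1/N$. Hence, uniformly in $k$,
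$$\mathbb E\big|m_k^\top(\beta^*-m_k)\big|=o(1),\qquad\mathbb E\Big|\|\beta^*-m_k\|^2-\mathrm{tr}\,\Gamma_k\Big|\le\frac1N+o(1).\tag{A.4}$$

**Change of measure.** Let $\mu$ be the product of the law of $\xi$, the law of $X$, and Lebesgue measure for $y$. Let $\mathcal Z$ be the density of $(\xi,X,y)$ with respect to $\mu$. For every nonnegative function $F$ of $(\xi,X,y)$,
$$\mathbb E[F/\mathcal Z]\le\int F\,d\mu.\tag{A.5}$$
For a triple $\theta=(b,h,v)$, put $\Delta(\theta)=L(\theta)+\log\mathcal Z$.

**Types of residuals.** For $j=1,2,3$ let
$$\mathcal R_j=\Big\{r\in\mathbb R^n:\sum_i|r_i|^\kappa\le jn\log n\Big\}.$$
Let $\mathcal E$ be the event that $y-Xb\in\mathcal R_1$ for all $b\in\mathbb B$. Since $\mathbb E\|X\|_{op}^2\le Cn$, Markov's inequality gives $\mathbb P(\mathcal E)\to1$.

Let $[r]$ be the vector $r$ with entries rounded toward zero to the grid $(\log n)^{-1}\mathbb Z$. A *type* is the set of all coordinate permutations of $[r]$, for some $r\in\mathcal R_3$. There are $e^{o(n)}$ types. Indeed, at most $3n^{1-\kappa/2}\log n$ entries exceed $\sqrt n$ in absolute value, and each has polynomially many possible values. The other entries are described by $O(\sqrt n\log n)$ counts.

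For a type $A$, define, with $\sup\emptyset=0$,
$$S_{A,h,v}=\sup\big\{e^{-L(b,h,v)}:\ y-Xb\in\mathcal R_3,\ [y-Xb]\in A\big\},\qquad S=\max_{A,h,v}S_{A,h,v}.$$

**Proposition 5 (Kraft inequality).** *Uniformly over $(A,h,v)$,*
$$\int S_{A,h,v}\,d\mu\le e^{o(n)}\int_{\mathbb R^n}\max_{a\in A}\prod_{i=1}^n\exp\Big(-\rho_{h,v}(a_i)-\frac{(w_i-a_i)^2}{2v}\Big)dw.\tag{A.6}$$
*Consequently $\int S\,d\mu\le e^{o(n)}$, and the negative part of $\inf_\theta\Delta(\theta)$ has expectation $o(n)$.*

**Proposition 6.** *For a suitable $N=N(\eta,\mathcal N)\ge\eta^{-3}$ and $n$ large, the following holds. For each $k\le n$ there is an $\mathcal F_k$-measurable triple $\theta_k=(b_k,h(f),v_k)$ with $\|b_k-m_k\|\le n^{-2}$, $|v_k-\mathrm{tr}\,\Gamma_k|\le1/N+n^{-4}$ and*
$$\mathbb E\,\Delta(\theta_k)\le C\log(1/\eta)\,(n-k)+4\eta^3n.$$

**Proposition 7.** *There is $c_0\in(0,1]$, depending only on $\mathcal N$, with the following property. Fix $\delta\in(0,1)$, let $n-k\ge\eta^2n$, and let $e$ be an $\mathcal F_k$-measurable unit vector. With probability $1-o(1)$, every triple $\theta=(b,h,v)$ with $|e^\top(b-\beta^*)|\ge\delta$ satisfies $\Delta(\theta)\ge c_0\delta^2(n-k)$.*

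### A.2 Proofs of the theorems

**Proof of Theorem 1.** Take $\delta$ small in terms of $\alpha$, with $1/\delta$ an integer, and then $\eta$ small in terms of $\delta$. For $q\in\{0,\delta,2\delta,\dots,1\}$ put
$$t_q=\Big\lceil\frac{4n\eta^{1+q}}{c_0\delta^2}\Big\rceil,\qquad k_q=n-t_q.$$
Then $t_q\ge\eta^2n$ and $k_q\ge k_0\ge n_\alpha$. Let $\Omega$ be the event that the following hold for every $q$, with $k=k_q$:

- (a) $\inf\Delta\ge-\eta^2n$ and $\Delta(\theta_n)\le\eta^2n$.
- (b) $\Delta(\theta_k)\le\delta^{-2}\log(1/\eta)\,t_q$.
- (c) The conclusion of Proposition 7 holds for $e=m_k/\|m_k\|$, where $e$ is a fixed unit vector if $m_k=0$.
- (d) Each of $|m_k^\top(\beta^*-m_k)|$, $|m_{k_0}^\top(m_k-m_{k_0})|$ and $\big|v_k-\|\beta^*-m_k\|^2\big|$ is at most $\delta$.

By Proposition 5, the bound of Proposition 6 also holds for the positive part of $\Delta(\theta_k)$, up to $o(n)$. So (a) fails with probability at most $4\eta+o(1)$, and each instance of (b) fails with probability at most $C\delta^2$. For (d), use (A.4) and the identity $m_{k_0}^\top(m_k-m_{k_0})=\mathbb E[m_{k_0}^\top(\beta^*-m_{k_0})\mid\mathcal F_k]$. Altogether, $\mathbb P(\Omega^c)\le C\delta$.

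Work on $\Omega$, and let $\theta=(b,h,v)$ be any approximate minimizer. For every $k$,
$$\Delta(\theta)-n\eta^{1+\|b\|^2}\le\Delta(\theta_k)-n\eta^{1+\|b_k\|^2}+\eta^2n.\tag{A.7}$$
Choose $q$ with $q\le\|b\|^2<q+\delta$, and write $m=m_{k_q}$.

Taking $k=n$ in (A.7) and using (a) gives
$$\Delta(\theta)\le3n\eta^{1+q}<c_0\delta^2t_q.\tag{A.8}$$
By (c), $|m^\top(b-\beta^*)|\le\delta$. By (d), it follows that $|m^\top(b-m)|\le2\delta$.

Taking $k=k_q$ in (A.7) and using (a) and (b) gives
$$\eta^{\|b_{k_q}\|^2-q}\le C\delta^{-4}\log(1/\eta)\le\eta^{-\delta}.$$
Hence $\|b_{k_q}\|^2\ge q-\delta$, and so $\|b\|^2\le\|m\|^2+3\delta$. Combining the two conclusions,
$$\|b-m\|^2=\|b\|^2-\|m\|^2-2m^\top(b-m)\le7\delta.\tag{A.9}$$

Finally, (d) yields
$$\|\beta^*-m\|^2\le\|\beta^*\|^2-\|m\|^2+2\delta\le\|\beta^*\|^2-\|m_{k_0}\|^2+4\delta\le\|\beta^*-m_{k_0}\|^2+6\delta.$$
On $\Omega$, every approximate minimizer therefore has squared error at most $\|\beta^*-m_{k_0}\|^2+C\sqrt\delta$. Off $\Omega$, the squared error is at most 4. Since $\mathbb E\|\beta^*-m_{k_0}\|^2\le\mathrm{Bayes}(n_\alpha)$, the theorem follows. ∎

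**Proof of Theor 2.** Projecting $\tilde\beta$ onto $\mathbb B$ can only reduce its risk, so assume $\tilde\beta\in\mathbb B$. The laws of the data under $(\beta,f)$ and $(\beta',f')$ are within $n(\|f-f'\|_1+M\|\beta-\beta'\|)$ in total variation. Thus the risk functions of all $\mathbb B$-valued estimators are uniformly equicontinuous on the totally bounded set $\mathbb B\times\mathcal N$. It suffices to prove the claim, with $\alpha$ in place of $2\alpha$, on a fine finite net $\{(\beta_j,f_j)\}$.

For a probability vector $\pi$ on this net, let $\Pi(\pi)$ be the first marginal of the average of $\pi$ and the uniform distribution. The first marginal of $\pi$ has divergence at most $\log2$ from $\Pi(\pi)$.

Let $O_\pi(b)$ be the objective in (1.4) for $\Pi(\pi)$, minimized over $(h,v)$. Define
$$D_j(\pi)=\mathbb E_{\beta_j,f_j}\Big[\sup_{b\in\mathbb B}\big\{\|b-\beta_j\|^2-O_\pi(b)+\min O_\pi\big\}-\|\tilde\beta-\beta_j\|^2\Big].$$
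The supremum is at least the squared error of any exact minimizer. It involves only points whose objective is within 4 of the minimum, and these are approximate minimizers. Theorem 1, applied with the prior $\pi$, therefore gives
$$\sum_j\pi_jD_j(\pi)\le\alpha\qquad\text{for every }\pi.\tag{A.10}$$

The set where $G_v$ is finite does not depend on $\pi$. Replacing $\pi$ by $\pi'$ changes $G_v$ on this set by at most $\max|\log(\Pi(\pi)/\Pi(\pi'))|$. So each $D_j$ is continuous on the simplex. By Brouwer's theorem, the map
$$\pi_j\mapsto\frac{\pi_j+(D_j(\pi)-\alpha)_+}{1+\sum_l(D_l(\pi)-\alpha)_+}$$
has a fixed point $\pi$. If some $D_j(\pi)$ exceeded $\alpha$, then $\pi$ would be proportional to $((D_j(\pi)-\alpha)_+)_j$, contradicting (A.10). Hence $D_j(\pi)\le\alpha$ for all $j$, and $\Pi(\pi)$ has the required property. ∎

**Proof of Theorem 4.** Write $\rho=\rho_{f,v}$ and $\varphi(w)=w^2/2+v\log f_v(w)$. Up to an additive constant, $\varphi/v$ is a log-Laplace transform, so $\varphi$ is strictly convex. Its derivative is
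$$T_v(w)=\mathbb E[\varepsilon_1\mid\varepsilon_1+\sqrt vZ=w].$$
Also $\varphi''\le C$ for $v\le1$, because $f$ is Gaussian or satisfies $|f''|\le Cf$. Definition (1.2) says that $v\rho(a)+a^2/2$ is the convex conjugate $\varphi^*(a)$. Hence
$$\rho(a)+\frac{(w-a)^2}{2v}+\log f_v(w)=\frac{\varphi^*(a)+\varphi(w)-aw}{v}\ge c\,(a-T_v(w))^2,$$
and the left side vanishes at $a=T_v(w)$. In particular $T_v=\mathrm{prox}[v\rho]$.

The integral in (A.6) is thus at most $\mathbb E\exp(-c\,\mathrm{dist}(T_v(W),A)^2)$, where $W$ has iid entries with density $f_v$. Suppose the empirical distribution of the type $A$ is at $d_{BL}$-distance at least $\delta$ from $\nu_v$. By McDiarmid's inequality, for $n$ large the empirical distribution of $T_v(W)$ is within $\delta/2$ of $\nu_v$, except with probability $e^{-c\delta^2n}$. When it is, $\mathrm{dist}(T_v(W),A)\ge\delta\sqrt n/2$. So the integral is at most $2e^{-c\delta^2n}$.

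Sum over such types and over $v$, and apply (A.5). For a smaller $c$ and with probability $1-o(1)$, every triple with $\Delta(b,f,v)\le c\delta^2n$ has a residual distribution within $2\delta$ of $\nu_v$.

For $\eta$ small, on $\Omega$, this applies to $(\hat\beta_\Pi,f,\hat v)$ by (A.8), which proves the second claim. It also applies to the corresponding $\theta_{k_q}$ by (b). On the event $\|X\|_{op}\le C\sqrt n$, which has probability $1-o(1)$, (A.9) shows that the two residual vectors are within $C\sqrt{n\delta}$. Hence
$$d_{BL}(\nu_{\hat v},\nu_{v_{k_q}})\le C\sqrt\delta.$$
By (d) and (A.9), $v_{k_q}$ is within $C\sqrt\delta$ of $\|\hat\beta_\Pi-\beta^*\|^2$. It remains to show that the continuous map $v\mapsto\nu_v$ on $[0,1]$, with $T_0$ the identity, is injective. Its inverse is then uniformly continuous, and the first claim follows for $\delta$ small.

For $v<v'$, let $Y=\varepsilon_1+\sqrt vZ$ and $Y'=Y+\sqrt{v'-v}\,Z'$, with $Z'$ an independent standard normal. Put $U=T_v(Y)$ and $U'=T_{v'}(Y')$. Then $U-U'$ is integrable, has conditional mean zero given $Y'$, and is not almost surely zero. For $\chi(u)=\sqrt{1+u^2}$, strict convexity gives $\mathbb E[\chi(U)-\chi(U')]>0$. If $U$ and $U'$ had the same law, then $\mathbb E[\chi(U)\wedge t-\chi(U')\wedge t]=0$ for all $t$. Dominated convergence as $t\to\infty$ gives a contradiction. ∎

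## Appendix B. Probabilistic tools and their proofs

### B.1 The Kraft inequality

We use the following case of the theorem of Gordon (1985). Let $(U_{ij})$ and $(V_{ij})$ be finite centered Gaussian arrays with $\mathbb EU_{ij}U_{i'j'}\ge\mathbb EV_{ij}V_{i'j'}$, with equality when $i=i'$. Then for any constants $c_{ij}$, the variable $\min_i\max_j(U_{ij}+c_{ij})$ is stochastically larger than $\min_i\max_j(V_{ij}+c_{ij})$.

**Lemma 8.** *Let $\mathcal T\subset\mathbb R^p$, $g:\mathcal T\to\mathbb R$ and $\lambda>0$. Let $A\subset\mathbb R^n$ be finite and nonempty, let $d_A$ be the distance to $A$, and let $\zeta\sim N(0,I_p)$. Then*
$$\mathbb E_X\int\sup_{b\in\mathcal T}e^{-g(b)-\lambda d_A(y-Xb)}dy\le\mathbb E\Big[\sup_{b\in\mathcal T}e^{\lambda\zeta^\top b-\lambda^2\|b\|^2/2-g(b)}\Big]\int e^{-\lambda d_A(w)}dw.$$

*Proof.* Both suprema can be restricted to a countable dense subset of the graph of $g$. By monotone convergence we may assume that $\mathcal T$ is finite.

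Suppose first that $\|b\|=R$ on $\mathcal T$, and fix $y$. Use the outer index $(b,a)\in\mathcal T\times A$ and the inner index $u$ with $\|u\|=\lambda$, approximating this sphere by finite sets. With independent standard Gaussians $Z\in\mathbb R$ and $\zeta'\in\mathbb R^n$, compare
$$u^\top Xb+\lambda RZ\qquad\text{and}\qquad R\,u^\top\zeta'-\lambda\zeta^\top b.$$
Their covariances differ by $(\lambda^2-u^\top u')(R^2-b^\top b')$. This is nonnegative, and zero when the outer indices agree.

Add the constants $u^\top(a-y)+g(b)$, and apply Gordon's theorem to the decreasing function $t\mapsto e^{-t}$. We obtain
$$e^{\lambda^2R^2/2}\,\mathbb E\max_be^{-g(b)-\lambda d_A(y-Xb)}\le\mathbb E\,e^{-\lambda d_A(y-R\zeta')}\ \mathbb E\max_be^{\lambda\zeta^\top b-g(b)}.$$
Integrating over $y$ proves the lemma in this case.

In general, apply this case to the vectors $(b,c_b)\in\mathbb R^{p+1}$, where $c_b=\sqrt{R^2-\|b\|^2}$, and let $R\to\infty$. If $x_0$ is the new column of $X$, translate $y$ by $Rx_0$. Since $c_b-R\to0$, Fatou's lemma shows that the lower limit of the left side is at least the desired left side.

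On the right, shift the new Gaussian coordinate $\zeta_0$ by $\lambda R$. The expectation becomes
$$\mathbb E\max_b\exp\big(\lambda\zeta^\top b+\lambda(\zeta_0+\lambda R)(c_b-R)-g(b)\big).$$
It converges to the desired expectation, because $R(c_b-R)\to-\|b\|^2/2$. ∎

The next lemma is what makes convexity of the loss unnecessary.

**Lemma 9.** *Let $A$ be the set of all coordinate permutations of one vector, and let $v>0$. There is $\lambda\in(0,2\sqrt{n/v}\,]$ such that*
$$e^{\lambda^2v/2}\int e^{-\lambda d_A(w)}dw\le e^{3\sqrt n}\int e^{-d_A(w)^2/(2v)}dw.$$

*Proof.* Let $\mathcal C$ be the convex cone of nondecreasing vectors, and let $a\in A\cap\mathcal C$. By the rearrangement inequality, $d_A(w)=\|w-a\|$ on $\mathcal C$. Hence
$$V(t):=\mathrm{vol}\{d_A\le t\}=n!\,\mathrm{vol}\{w\in\mathcal C:\|w-a\|\le t\}.$$
By the Brunn–Minkowski inequality, $V^{1/n}$ is concave. So $\log V$ is concave and $V(t)/t^n$ is nonincreasing.

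Let $t_*>0$ maximize $\log V(t)-t^2/(2v)$. Then $\lambda_*=t_*/v$ is a supergradient of $\log V$ at $t_*$. It follows that $\lambda_*\le n/t_*$, that is, $t_*\le\sqrt{nv}$.

Take $\lambda=\lambda_*+v^{-1/2}$. From $V(t)\le V(t_*)e^{\lambda_*(t-t_*)}$ we get
$$\int e^{-\lambda d_A}=\lambda\int_0^\infty e^{-\lambda t}V(t)\,dt\le\lambda\sqrt v\,V(t_*)\,e^{-t_*^2/v}.$$
To conclude, use $\lambda\sqrt v\le2\sqrt n$, the bound $\lambda^2v/2\le t_*^2/(2v)+\sqrt n+1/2$, and the inequality $V(t_*)e^{-t_*^2/(2v)}\le\int e^{-d_A^2/(2v)}$. ∎

**Proof of Proposition 5.** Fix $(A,h,v)$ and take $\lambda$ from Lemma 9. Apply the Gibbs variational inequality to each measure $Q$ admissible in (1.3). For every $b$, this gives
$$\lambda\zeta^\top b-\frac{\lambda^2}2(\|b\|^2+v)-G_v(b)\le\log\int e^{\lambda\zeta^\top\beta-\lambda^2\|\beta\|^2/2}\,d\Pi(\beta).$$
The last integral has expectation one. So, with $g=G_v$ on the set where it is finite, the expectation on the right side of Lemma 8 is at most $e^{\lambda^2v/2}$.

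Let $\ell_A$ be the common value of $\sum_i\rho_{h,v}(a_i)$ over $a\in A$. If $[r]\in A$, then
$$\sum_i\rho_{h,v}(r_i)\ge\ell_A-o(n),\qquad\lambda d_A(r)\le\frac{2n\sqrt N}{\log n}=o(n).$$
For regular $h$, the first inequality is the Lipschitz property. For (3.1), it holds because we round toward zero. Lemmas 8 and 9 now give
$$\int S_{A,h,v}\,d\mu\le e^{o(n)-\ell_A}\,e^{\lambda^2v/2}\int e^{-\lambda d_A}\le e^{o(n)-\ell_A}\int e^{-d_A^2/(2v)},$$
which is (A.6).

By (1.2), the integrand in (A.6) is at most $\prod_ih_v(w_i)$, whose integral is one. Summing over the $e^{o(n)}$ triples $(A,h,v)$ gives $\int S\,d\mu\le e^{o(n)}$.

On $\mathcal E$ we have $-\inf\Delta=\log(S/\mathcal Z)$, and $\mathbb E\log(1+S/\mathcal Z)=o(n)$ by (A.5) and Jensen's inequality.

It remains to bound the contribution of $\mathcal E^c$. Since $\rho_{h,v}\ge-\log h_v\ge\frac12\log(2\pi/N)$, we have $-\inf L\le O(n)$. Let $\mathcal Z_0=\prod_ih_0(y_i)$, with $h_0$ the Cauchy density. Then
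$$-\log\mathcal Z\le\log(1+\mathcal Z_0/\mathcal Z)-\log\mathcal Z_0.$$
The first term has expectation at most $\log2$, by (A.5). The second has $L^2$ norm $O(n)$, by the moment assumption. Since $\mathbb P(\mathcal E^c)\to0$, the Cauchy–Schwarz inequality shows that $\mathcal E^c$ contributes $o(n)$. ∎

### B.2 The posterior mean is nearly a minimizer

**Proof of Proposition 6.** Fix $k$, and write $m=m_k$ and $h=h(f)$. Let $v$ be the smallest grid point that is at least $\min(1,\mathrm{tr}\,\Gamma_k+n^{-4})$. Partition $\mathbb R^p$ into cubes of diameter $n^{-2}$. Let $\mathsf G$ be the discrete random variable consisting of $h$, $v$ and the cube containing $m$.

Let $Q$ be the law of $\beta^*$ given $\mathsf G$, and let $b$ be its mean. Then $\|b-m\|\le n^{-2}$, and the total variance of $Q$ is at most $v$. We take $\theta_k=(b,h,v)$. By (1.3),
$$\mathbb E\,G_v(b)\le\mathbb E\,\mathrm{KL}(Q\|\Pi)=I(\beta^*;\mathsf G)+\mathrm{KL}(\Pi_0\|\Pi).\tag{B.1}$$

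Write $\rho=\rho_{h,v}$ and $r=y-Xb$. The main step is to prove
$$\sum_{i\le k}\mathbb E\rho(r_i)\le k\,\mathbb E\,\mathrm{Ent}(f)+I(\beta^*;\mathcal F_k\mid\mathsf G)+2\eta^3n+o(n).\tag{B.2}$$

*Test functions.* Suppose first that $h$ is regular. For $i\le k$, let $\tilde r_i$ be $r_i$ rounded to $n^{-1}\mathbb Z$, and let $\lambda_i$ attain the infimum in (A.1) at $\tilde r_i$. Define
$$\phi_i(t)=\log h(\tilde r_i-t)+\rho(\tilde r_i)-\lambda_it.$$
Then $\mathbb E_Ze^{\phi_i(\sqrt vZ)}=1$, and $|\phi_i'|$ and $|\phi_i''|$ are bounded independently of $N$ and $n$.

Put $z_i=x_i^\top(\beta^*-b)=r_i-\varepsilon_i$. Its conditional mean given $\mathcal F_k$ is $x_i^\top(m-b)$, so $\mathbb E[\lambda_iz_i]=o(1)$. With (A.2), this gives
$$\mathbb E\phi_i(z_i)\ge\mathbb E\rho(r_i)-\mathbb E\,\mathrm{Ent}(f)-\eta^3-o(1).\tag{B.3}$$

In the Gaussian case,
$$\log h(\varepsilon_i)+\rho(r_i)=\frac{r_iz_i}{\sigma^2}-\frac{z_i^2}{2\sigma^2}+\frac12\log(1+v/\sigma^2),$$
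and $\mathbb E[r_iz_i]=o(1)$ for the same reason. Choose a smooth function $H$ with bounded first and second derivatives such that $0\le H(t)\le t^2/(2\sigma^2)$ and
$$-\log\mathbb Ee^{-H(\sqrt vZ)}\ge\tfrac12\log(1+v/\sigma^2)-\eta^3\qquad\text{for all }v\le1.$$
Then $\phi_i(t)=-H(t)-\log\mathbb E_Ze^{-H(\sqrt vZ)}$ has all the preceding properties, including (B.3).

In both cases, $b$, $Q$ and the $\phi_i$ are functions of $\mathsf G'=(\mathsf G,\tilde r_1,\dots,\tilde r_k)$. At most $e^{Cn\log n}$ cubes meet $\mathbb B$, and $\mathbb E\log(1+n|\tilde r_i|)\le C\log n$. Therefore $\mathrm{Ent}(\mathsf G')=O(n\log n)$.

*Replicas.* Let $J=\lceil n^{1/8}\rceil$. Given $\mathcal F_k$, draw $\beta^1,\dots,\beta^J$ independently from the posterior. Let $B$ be the Gram matrix of the vectors $\beta^j-b$, and put $\Xi=\sum_{j,l}|B_{jl}-v1\{j=l\}|$. By (A.3) for the off-diagonal entries and (A.4) for the diagonal entries,
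$$\mathbb E\,\Xi/J\le2/N+CJn^{-1/4}+o(1)=2/N+o(1).\tag{B.4}$$

Interpolate the covariance of a centered Gaussian vector $U\in\mathbb R^J$ linearly from $vI_J$ to $B$. Each second partial derivative of $\exp\sum_j\phi_i(U_j)$ is bounded by a constant times that function. By Gaussian integration by parts, $\log\mathbb E\exp\sum_j\phi_i(U_j)$ therefore has derivative at most $C_\eta\Xi$ along the interpolation, and it starts from zero. Here $C_\eta$ does not depend on $N$, $J$ or $n$. For an independent $x\sim N(0,I_p)$, this gives
$$\mathbb E_x\exp\Big(\sum_{j\le J}\phi_i(x^\top(\beta^j-b))-C_\eta\Xi\Big)\le1.\tag{B.5}$$

Let $P$ be the joint law of $(x_1,\dots,x_k,\mathsf G',\beta^1,\dots,\beta^J)$. Define a second law $P'$ as follows: $\mathsf G'$ has its true law, the $\beta^j$ are iid from $Q$ given $\mathsf G'$, and the rows are standard Gaussian and independent of all these variables. The chain rule and convexity of relative entropy give
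$$\mathrm{KL}(P\|P')\le\mathrm{Ent}(\mathsf G')+J\,I(\beta^*;\mathcal F_k\mid\mathsf G).$$

Consider
$$W=\sum_{i\le k}\sum_{j\le J}\phi_i(x_i^\top(\beta^j-b))-C_\eta k\,\Xi.$$
By (B.5), $\mathbb E_{P'}e^W\le1$, so $\mathbb E_PW\le\mathrm{KL}(P\|P')$. Each replica has the same conditional law as $\beta^*$ given $\mathcal F_k$. Dividing by $J$ and using (B.4), we get
$$\sum_{i\le k}\mathbb E\phi_i(z_i)\le I(\beta^*;\mathcal F_k\mid\mathsf G)+2C_\eta n/N+o(n).$$
Choose $N\ge\max(1,2C_\eta)\,\eta^{-3}$. With (B.3), this proves (B.2).

*Conclusion.* For $i>k$, the pair $(x_i,\varepsilon_i)$ is independent of $(\beta^*,\mathcal F_k)$ given $f$. So (A.2) gives $\mathbb E\rho(r_i)\le\mathbb E\,\mathrm{Ent}(f)+C\log(1/\eta)$. Add these bounds to (B.1) and (B.2). Since $\mathsf G$ is $\mathcal F_k$-measurable,
$$\mathbb EL(\theta_k)\le n\,\mathbb E\,\mathrm{Ent}(f)+I(\beta^*;\mathcal F_k)+C\log(1/\eta)(n-k)+3\eta^3n+o(n).$$
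On the other hand,
$$-\mathbb E\log\mathcal Z=\mathrm{Ent}(y\mid X,\xi)\ge n\,\mathbb E\,\mathrm{Ent}(f)+I(\beta^*;X,y\mid\xi).$$
Finally, $I(\beta^*;\mathcal F_k)\le I(\beta^*;X,y\mid\xi)+o(n)$ by (A.3). Subtracting proves the proposition. ∎

### B.3 Near-minimizers agree with the signal in predictable directions

**Proof of Proposition 7.** Put $t=n-k$. For $i>k$, write $x_i=z_ie+x_i^\perp$ with $z_i=e^\top x_i$. For $a\in n^{-2}\mathbb Z\cap[-1,1]$, put $y_i^a=y_i-az_i$.

Lebesgue measure is translation invariant. Hence, for each $a$, the measure $\mu$ factors as the standard Gaussian law of $z=(z_i)_{i>k}$ times a measure for
$$\mathcal D_a=\big(\xi,\ (x_i,y_i)_{i\le k},\ (x_i^\perp,y_i^a)_{i>k}\big).$$

Let $r^a(b)$ be the residual vector $y-Xb$ with its last $t$ entries replaced by $y_i^a-b^\top x_i^\perp$. Define
$$S_a=\sup\Big\{e^{-\sum_i\rho_{h,v}(r_i^a(b))-G_v(b)}:\ |e^\top b-a|\le n^{-2},\ r^a(b)\in\mathcal R_2\Big\},$$
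where the supremum also runs over the grid of $(h,v)$. This is a function of $\mathcal D_a$.

If $\|z\|\le n$ and $|e^\top b-a|\le n^{-2}$, then $\|r^a(b)-(y-Xb)\|\le1/n$. For $n$ large, a perturbation of this size maps $\mathcal R_1$ into $\mathcal R_2$ and $\mathcal R_2$ into $\mathcal R_3$, and changes the total loss on these sets by at most 1. Thus $S_a\le3S$ on $\{\|z\|\le n\}$. This event has Gaussian probability at least $1/2$, so the product structure and Proposition 5 give
$$\int S_a\,d\mu\le6\int S\,d\mu\le e^{o(n)}.\tag{B.6}$$

By the moment assumption, there is $s_0\in(0,1]$ such that $|\mathbb E_fe^{\mathrm is_0\varepsilon_1}|\ge1/2$ for all $f\in\mathcal N$. Consider the statistics
$$U_a=\frac1t\sum_{i>k}z_i\exp(\mathrm is_0y_i^a).$$
Under $\mu$, for fixed $\mathcal D_a$, the real and imaginary parts of $U_a$ are centered Gaussians with variance at most $1/t$. With (B.6), for every $u>0$,
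$$\int\sum_aS_a\,1\{|U_a|\ge u\}\,d\mu\le e^{o(n)-tu^2/4}.\tag{B.7}$$

Under the true law, given $(\beta^*,f,\mathcal F_k)$, the statistic $U_a$ is an average of iid sub-Gaussian variables. By Gaussian integration by parts, their mean is
$$\mathrm is_0\,(e^\top\beta^*-a)\,\exp\big(-s_0^2\|\beta^*-ae\|^2/2\big)\,\mathbb E_f\exp(\mathrm is_0\varepsilon_1).$$
Its modulus is at least $s_0|e^\top\beta^*-a|/16$. Take $u=s_0\delta/64$. By a union bound over the $O(n^2)$ values of $a$, with probability $1-o(1)$ we have $|U_a|\ge u$ whenever $|a-e^\top\beta^*|\ge\delta/2$.

By (A.5), (B.7) and Markov's inequality, with probability $1-o(1)$ all these values of $a$ satisfy
$$S_a\le\mathcal Z\exp(-tu^2/8).$$
Intersect with $\mathcal E\cap\{\|z\|\le n\}$. Let $\theta=(b,h,v)$ have $b\in\mathbb B$ and $|e^\top(b-\beta^*)|\ge\delta$, and let $a$ be the grid point nearest to $e^\top b$. Then $\exp(-L(\theta))\le3S_a$, so $\Delta(\theta)\ge tu^2/8-\log3$. For $b\notin\mathbb B$ we have $\Delta(\theta)=\infty$. The proposition follows with $c_0=2^{-16}s_0^2$. ∎
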